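\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathbf H}

\begin{document}

\title{On the central limit theorem for random MAX $k$-SAT\\ and diluted spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bayati, Gamarnik and Tetali (2013) proved a law of large numbers for the optimum of a sparse random $k$-SAT formula. We prove the central limit theorem (CLT), together with convergence of the variance, for every $k\ge2$ and every clause density. We obtain the same result, at all densities and all positive temperatures, for the free energies of the $k$-SAT, hard-core, antiferromagnetic Potts and Viana--Bray models. Neither replica symmetry nor decay of correlations is assumed. The proofs decompose the optimum by commuting projections and show that only the projections on trees survive. The main step is a quenched statement: once a subcritical part of the instance is frozen, the cost of adding a tree is asymptotically the same for all typical frozen parts.
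\end{abstract}

\section{Introduction}

A random $k$-SAT formula with $n$ variables and about $cn$ clauses is not satisfiable when $c$ is large, and one then asks how many clauses must be violated. This number is concentrated in a window of width $O(\sqrt n)$ (Broder et al.\ (1993)). Its size was estimated by Coppersmith et al.\ (2004) and by Achlioptas et al.\ (2007), and Bayati et al.\ (2013) proved that it obeys a law of large numbers. The next question is whether its fluctuations are Gaussian. The difficulty is that a single new clause may change the optimal assignment everywhere. The effect of a clause is therefore not known to be determined by its neighborhood, and this is the property on which the usual methods of normal approximation rest.

Central limit problems for random optimization are discussed in Chatterjee (2014). On sparse random graphs, Cao (2021) proved a general CLT under a long range independence property, and Glasgow et al.\ (2025) treated the matching number. Chatterjee et al.\ (2024) showed that the number of solutions of a satisfiable random 2-SAT formula is asymptotically log-normal. Fluctuations of diluted free energies were found by Guerra and Toninelli (2004) and by Coja-Oghlan et al.\ (2018) in the replica symmetric phase. At low temperature, Chen et al.\ (2017) proved a CLT for fully connected spin glasses in an external field, using the Parisi formula. Recent CLTs for other optimization problems are due to Mordant (2026) and Su (2026). To our knowledge, no CLT was available for MAX $k$-SAT at densities where a linear number of clauses must be violated, or for the above diluted models at arbitrary density and temperature.

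We prove these theorems here. Our use of projections follows the work of Zhang, Reding and Peligrad (2020) on the quenched CLT for random fields. They freeze a part of the randomness, split the variable of interest by commuting projections, replace the projections by their limits, and read off the CLT from the resulting ortho-martingale. Our argument has a similar outline, with one parameter for each possible clause. For graph statistics these projections give the orthogonal decomposition of Janson (1994). Zhang et al.\ control their projections by a Hannan summability condition, which we have no way to check here. We use instead the concavity supplied by the interpolation method of Franz and Leone (2003), Panchenko and Talagrand (2004), Bayati et al.\ (2013) and Salez (2016). Playing this kind of concavity against convexity is the idea behind the differentiability of the Parisi formula (Panchenko (2008)). It does not apply directly to an integer valued optimum. The new ingredient at zero temperature is that rare variables of high degree act as switches, which compare the cost of many copies of a tree with a known price.

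Section 2 contains the notation and the results. Section 3 gives a general criterion for the approximation and verifies it for MAX $k$-SAT. Positive temperatures are treated in Section 4, and instances with a fixed number of constraints in Section 5. The Appendix collects the standard facts that we use.

\section{Preliminaries and Results}

Fix $k\ge2$ and $c>0$. There are $n$ variables, and an assignment $\xi$ gives each of them a spin in a finite set $\Sigma$. A \emph{constraint} acts on $k$ variables and is violated by certain values of their spins. We consider four models.

\begin{itemize}
\item[(a)] \emph{$k$-SAT.} Here $\Sigma=\{0,1\}$, with $1$ meaning true. Each set of $k$ variables carries $2^k$ possible clauses, labelled by the signs of their literals.
\item[(b)] \emph{Hard-core model.} Here $k=2$, $\Sigma=\{0,1\}$, and an edge $uv$ is violated if $\xi_u=\xi_v=1$.
\item[(c)] \emph{Antiferromagnetic Potts model.} Here $k=2$, $\Sigma=\{1,\dots,q\}$ with $q\ge2$, and $uv$ is violated if $\xi_u=\xi_v$.
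\item[(d)] \emph{Viana--Bray model.} Here $k=2$, $\Sigma=\{-1,1\}$, and an edge $uv$ with label $J=\pm1$ is violated if $\xi_u\xi_v\ne J$.
\end{itemize}

Let $\mathcal E_n$ be the set of possible constraints. The random instance $G_n$ contains each of them independently with probability $p=cn/|\mathcal E_n|$, which is of order $n^{1-k}$. We write $|G|$ for the number of constraints of $G$ and $W(G,\xi)$ for the number violated by $\xi$. For \emph{MAX $k$-SAT} we put
\[
W(G)=\min_\xi W(G,\xi),\qquad F(G)=-W(G).
\]
At \emph{positive temperature} we fix $\beta,\lambda\in(0,\infty)$ and put
\[
F(G)=\log\sum_\xi e^{-\beta W(G,\xi)}\ \text{ in (a), (c), (d)},\qquad
F(G)=\log\sum_{\xi:\,W(G,\xi)=0}\lambda^{\sum_v\xi_v}\ \text{ in (b)}.
\]
In every case $F$ is additive over disjoint unions, and for each constraint $e$
\begin{equation}\label{lip}
-C\le F(G+e)-F(G)\le0 .
\end{equation}
Here and below $C$ is a constant which does not depend on $n$ and may change from line to line.

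For MAX $k$-SAT the limit $w(c)=\lim EW(G_n)/n$ exists (Bayati et al.\ (2013); see also Lemma \ref{limit}). A first moment bound shows that $w(c)>0$ when $c>2^k\log2$.

\begin{theorem}\label{main}
Consider MAX $k$-SAT with any $k\ge2$ and $c>0$. Then $\Var W(G_n)/n$ converges to a finite limit $\sigma^2$, and
\[
\frac{W(G_n)-EW(G_n)}{\sqrt n}\Rightarrow N(0,\sigma^2).
\]
We have $\sigma>0$ if and only if $w(c)>0$. The largest number of satisfied clauses, $|G_n|-W(G_n)$, obeys the same limit theorem, with a variance that is positive for every $c$.
\end{theorem}

\begin{theorem}\label{positive}
In each of the models (a)--(d), for every $c>0$ and every positive temperature, $\Var F(G_n)/n\to\sigma^2\in(0,\infty)$ and $(F(G_n)-EF(G_n))/\sqrt n\Rightarrow N(0,\sigma^2)$.
\end{theorem}

For instance, the number of independent sets of an Erd\H os--R\'enyi graph is asymptotically log-normal for every value of the average degree.

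Both theorems come from an approximation, for which we need the projection operators. Let $x_e$ be the indicator of $e\in G_n$, let $E_e$ integrate over $x_e$, and let $D_eg=g|_{x_e=1}-g|_{x_e=0}$. For $S\subset\mathcal E_n$ put $D_S=\prod_{e\in S}D_e$ and $\chi_S=\prod_{e\in S}(x_e-p)$. The operators $E_e$ commute, and
\[
\PP_Sg:=\prod_{e\in S}(I-E_e)\prod_{e\notin S}E_e\,g=(ED_Sg)\,\chi_S .
\]
Thus $\PP_Sg$ is a martingale difference in each of the coordinates of $S$. The projections are orthogonal, $g=\sum_S\PP_Sg$, and
\begin{equation}\label{ES}
\Var g\le\sum_S|S|\,\|\PP_Sg\|_2^2=p(1-p)\sum_eE(D_eg)^2 .
\end{equation}

We view $S$ as a hypergraph on the $v(S)$ variables that it involves, with $\ell(S)$ components. Then
\begin{equation}\label{euler}
v(S)\le(k-1)|S|+\ell(S),
\end{equation}
with equality exactly when $S$ is a forest, that is, when its incidence graph has no cycle. Two sets have the same \emph{type} if they differ by a renaming of the variables. For a type $T$ of trees, let $\nu_T\in(0,\infty)$ be the limit of $n^{-1}p^{|T|}$ times the number of sets of type $T$.

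\begin{theorem}\label{approx}
In the setting of Theorem \ref{main} or Theorem \ref{positive}, write $F=F(G_n)$. For every tree $S$ with at least one constraint, $ED_SF$ converges to a number $\alpha_S$ which depends only on the type of $S$. With $M_{n,r}=\sum\alpha_S\chi_S$, where the sum is over the trees with $1\le|S|\le r$, we have
\begin{equation}\label{app}
\lim_{r\to\infty}\limsup_{n\to\infty}\frac1nE(F-EF-M_{n,r})^2=0 .
\end{equation}
Let $\alpha_1$ be the value of $\alpha_S$ for $|S|=1$, and let $\tilde\sigma^2=\sum_{|T|\ge2}\nu_T\alpha_T^2$. Then $\tilde\sigma^2<\infty$ and, with convergence of second moments,
\begin{equation}\label{joint}
n^{-1/2}\big(|G_n|-cn,\ F-EF\big)\Rightarrow(Z_1,\ \alpha_1Z_1+Z_2),
\end{equation}
where $Z_1\sim N(0,c)$ and $Z_2\sim N(0,\tilde\sigma^2)$ are independent.
\end{theorem}

The number $\alpha_1$ does not depend on the label of the constraint, because the labels are exchanged by flipping spins. In Theorems \ref{main} and \ref{positive} we have $\sigma^2=c\alpha_1^2+\tilde\sigma^2$. The first term is due to the random number of constraints, and it disappears when this number is fixed.

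\begin{corollary}\label{fixed}
Let $G_{n,m}$ be a uniformly chosen set of $m$ constraints, and take $m=\lfloor cn\rfloor$. In the same setting, $\Var F(G_{n,m})/n\to\tilde\sigma^2$ and
\[
\frac{F(G_{n,m})-EF(G_{n,m})}{\sqrt n}\Rightarrow N(0,\tilde\sigma^2).
\]
For MAX $k$-SAT, $\tilde\sigma>0$ if and only if $w(c)>0$.
\end{corollary}

\begin{remark}
The proofs give no rate of convergence. They do not cover (b)--(d) at zero temperature, so we make no claim about the independence number or MAX CUT. The switch of Lemma \ref{switch} needs a variable whose value can be strongly biased in either direction, and we do not know how to build one in those models.
\end{remark}

\section{Proofs}

The plan is the following. We freeze the constraints that meet a small set of variables, and average over all the others. The frozen constraints form small trees. If the cost of a tree does not depend on what else has been frozen, then the conditional mean of $F$ is almost a sum over these trees. Its projections on disconnected sets are then negligible, and by symmetry so are those of $F$. Everything up to Proposition \ref{criterion} applies to all our models.

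\subsection*{Systems and their background}

A \emph{system} $H$ is a finite set of variables, each declared to be a \emph{port} or \emph{private}, with a finite list of constraints. For auxiliary purposes we allow two extensions. In model (a), clauses may be repeated and may have fewer than $k$ literals; an empty clause is always violated. At positive temperature, a component may carry an extra Gibbs factor $e^h$, where $h$ is a function of its private spins.

The components of $H$ are called \emph{blocks}. The size $\|H\|$ is the number of variables, plus the number of constraints, plus the sum of the norms $\|h\|_\infty$. We write $H\sqcup H'$ for a disjoint union and $NH$ for $N$ disjoint copies of $H$. The system $H^\circ$ consists of the ports of $H$, with no constraints.

Fix a small $\delta>0$ and put $\gamma=c(1-\delta)^{k-1}$. If $H$ has set of ports $U$, its \emph{background} consists of a Poisson number, with mean $\gamma|U|$, of independent constraints. Each is placed on a uniform element of $U^k$ and has a uniform label. Let $H^*$ be $H$ together with its background, and put
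\[
f(H)=EF(H^*).
\]
The bound \eqref{lip} remains true when a background constraint is added to a system.

In $G_n$, declare the variables in $V=\{1,\dots,\lfloor\delta n\rfloor\}$ private and the others ports. Let $\HH_n$ be the system formed by all the variables and by the constraints of $G_n$ that meet $V$. The remaining constraints can be coupled with the background so that the expected number of discrepancies is bounded. Hence
\begin{equation}\label{cond}
|E(F(G_n)\mid\HH_n)-f(\HH_n)|\le C .
\end{equation}

The first inequality of the next lemma is the usual interpolation bound. We include the proof because we need it for arbitrary systems.

\begin{lemma}\label{super}
For all systems, $f(H\sqcup H')\ge f(H)+f(H')$ and $|f(H\sqcup H')-f(H)|\le C\|H'\|$.
\end{lemma}

\begin{proof}
Consider positive temperature first. For an instance $G$ with Gibbs average $\langle\cdot\rangle$ and a probability $\mu$ on its ports, let $Q(\mu)$ be the mean of $F(G+e)-F(G)$ when $e$ has a uniform label and independent variables of law $\mu$. We claim that $Q$ is concave. In (a)--(c), put $\theta=1-e^{-\beta}$, or $\theta=1$ in (b). With replicas $\xi^1,\xi^2,\dots$,
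\[
F(G+e)-F(G)=-\sum_{r\ge1}\frac{\theta^r}r\big\langle 1\{\xi^1,\dots,\xi^r\text{ all violate }e\}\big\rangle .
\]
For $a\in\Sigma^r$ let $\mu_a=\mu\{u:(\xi^1_u,\dots,\xi^r_u)=a\}$. The mean over $e$ of the indicator is $2^{-k}(\mu_{0\dots0}+\mu_{1\dots1})^k$ in (a), $\mu_{1\dots1}^2$ in (b), and $\sum_a\mu_a^2$ in (c). Each is convex in $\mu$. In (d), the factor of an edge is proportional to $1+\vartheta J\xi_u\xi_v$ with $0<\vartheta<1$. Up to a constant, $Q(\mu)$ is then
\[
-\sum_{r\text{ even}}\frac{\vartheta^r}r\Big\langle\Big(\int\xi^1_u\cdots\xi^r_u\,\mu(du)\Big)^2\Big\rangle ,
\]
which is again concave.

Let $H$ and $H'$ have $u$ and $u'$ ports, and let $\mu,\mu',\bar\mu$ be uniform on the ports of $H$, $H'$ and $H\sqcup H'$. Interpolate linearly between the intensity of the two separate backgrounds and that of the joint background. By \eqref{poisson}, the derivative of $EF$ is
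\[
\gamma E\big[(u+u')Q(\bar\mu)-uQ(\mu)-u'Q(\mu')\big]\ge0 .
\]
This proves the first inequality. For MAX $k$-SAT, divide by $\beta$ and let $\beta\to\infty$.

The intensities of the backgrounds of $H\sqcup H'$ and of $H$ differ by a measure of total variation at most $2k\gamma u'$. Also $|F(H')|\le C\|H'\|$. The second inequality follows from \eqref{lip}.
\end{proof}

For a function $\kappa$ on the isomorphism types of blocks, put $\|\kappa\|=\sum_T|\kappa_T|\,\|T\|$. Let $m_T(H)$ be the number of blocks of $H$ of type $T$. We write $H_n\to\kappa$ if $\|m(H_n)/n-\kappa\|\to0$, where $n$ may run through any infinite set of integers.

\begin{lemma}\label{limit}
There is a concave function $\Lambda$ on $\{\kappa\ge0:\|\kappa\|<\infty\}$ such that $f(H_n)/n\to\Lambda(\kappa)$ whenever $H_n\to\kappa$.
\end{lemma}

\begin{proof}
Lemma \ref{super} gives $|f(H)-f(H')|\le C\|m(H)-m(H')\|$. Let $H_n\to\kappa$ and $H'_N\to\kappa$. Comparing $H'_N$ with $\lfloor N/n\rfloor H_n$ and using superadditivity, we get
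\[
\liminf_N\frac{f(H'_N)}N\ge\frac{f(H_n)}n-C\Big\|\kappa-\frac{m(H_n)}n\Big\| .
\]
Letting $n\to\infty$ shows that the limit exists and depends only on $\kappa$. If $H_n\to\kappa$ and $H'_n\to\kappa'$, then $H_n\sqcup H'_n$, indexed by $2n$, tends to $(\kappa+\kappa')/2$. So $\Lambda$ is midpoint concave. It is also Lipschitz, hence concave.
\end{proof}

Call a tree or a forest \emph{admissible} if it uses neither of the two extensions and each of its constraints contains a private variable. Single variables are admissible trees. By Lemma \ref{frozen}, if $\delta$ is small then $\HH_n$ converges in probability to a limit, which from now on is denoted by $\kappa$. Moreover $\kappa_T>0$ exactly when $T$ is an admissible tree. By \eqref{cond}, $EF(G_n)/n\to\Lambda(\kappa)$.

A deterministic sequence $H_n\to\kappa$ is called \emph{typical}. It stays typical when blocks of bounded total size are added or removed.

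\begin{definition}
Let $T,T'$ be systems with the same number of ports. We write $T\sim T'$ if there is a number $\phi$ such that
\[
\lim_{N\to\infty}\ \sup_{(H_n)\text{ typical}}\ \limsup_{n\to\infty}\Big|\frac{f(H_n\sqcup NT)-f(H_n\sqcup NT')}N-\phi\Big|=0 .
\]
\end{definition}

This is an equivalence relation, and $T\sim T'$ implies $T\sqcup K\sim T'\sqcup K$ for every system $K$.

\subsection*{The approximation}

\begin{prop}\label{criterion}
Suppose that, for some $\delta$ as in Lemma \ref{frozen}, we have $T\sim T^\circ$ for every admissible tree $T$. Then the conclusions of Theorem \ref{approx} hold.
\end{prop}

\begin{proof}
Let $\phi(T)$ be the constant in $T\sim T^\circ$. By Lemma \ref{super}, $|\phi(T)|\le C\|T\|$. Extend $\phi$ additively to admissible forests. Let $A(H)$ be the sum of $\phi(T)$ over those blocks $T$ of $H$ which are admissible trees.

\emph{Step 1: smoothing.} Let $\Gamma_n$ contain independent Poisson numbers of blocks of each type $T$, with means $n^{1/4}\kappa_T$. Put $\tilde f(H)=Ef(H\sqcup\Gamma_n)$, so that $|\tilde f-f|\le Cn^{1/4}$. We claim that, for every typical sequence and every admissible forest $K$,
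\begin{equation}\label{cav}
\tilde f(H_n\sqcup K)-\tilde f(H_n\sqcup K^\circ)\to\phi(K).
\end{equation}
By treating one block at a time, we may assume that $K=T$ is a tree. The function $d(H)=f(H\sqcup T)-f(H\sqcup T^\circ)$ is bounded, and
\[
f(H\sqcup NT)-f(H\sqcup NT^\circ)=\sum_{j=0}^{N-1}d\big(H\sqcup jT\sqcup(N-1-j)T^\circ\big).
\]
Substitute $H=H_n\sqcup\Gamma_n$ and take expectations. Adding a fixed admissible forest to $\Gamma_n$ changes its law by $o(1)$ in total variation. So the right side is $N\,Ed(H_n\sqcup\Gamma_n)+o(1)$. Since $E\|\Gamma_n\|=o(n)$, every subsequence has a further subsequence along which $H_n\sqcup\Gamma_n$ is almost surely typical. By bounded convergence, the limit points of the left side lie within $o(N)$ of $N\phi(T)$. Dividing by $N$ and letting $N\to\infty$ proves \eqref{cav}.

\emph{Step 2: the conditional mean is almost additive.} Let $e$ be a possible constraint that meets $V$. Let $K^+$ be the block of $\HH_n+e$ that contains $e$, let $K^-=K^+-e$, and let $H'$ consist of the other blocks. Then
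\[
D_e\tilde f(\HH_n)=\tilde f(H'\sqcup K^+)-\tilde f(H'\sqcup K^-).
\]
By Lemma \ref{frozen}, $H'\to\kappa$ in probability, $\|K^+\|$ has exponential tails, and $K^\pm$ are admissible forests with probability tending to one. Applying \eqref{cav} along subsequences, we see that $D_e(\tilde f-A)(\HH_n)\to0$ in probability. This variable is bounded by $C\|K^+\|$, so it tends to zero in $L^2$. Up to symmetry there are finitely many choices of $e$. Hence \eqref{ES} and \eqref{cond} give
\begin{equation}\label{add}
\Var\big(E(F\mid\HH_n)-A(\HH_n)\big)=o(n).
\end{equation}

\emph{Step 3: the projections.} Fix a type of nonempty sets of constraints, and let $S$ be a set of this type with all its variables in $V$. Then $\PP_SF=\PP_SE(F\mid\HH_n)$. The number of such sets is of order $n^{v(S)}$. By symmetry and \eqref{add},
\begin{equation}\label{coef}
n^{v(S)}p^{|S|}\,(ED_SF-ED_SA)^2=o(n),
\end{equation}
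where $A=A(\HH_n)$. Now $ED_SF$ takes the same value for all sets of the given type, whether or not they lie in $V$. Their total contribution to $\Var F$ is of order $n^{v(S)}p^{|S|}(ED_SF)^2$. There are three cases.

If $S$ is connected and is not a tree, then $n^{v(S)}p^{|S|}=O(1)$ by \eqref{euler}. Since $D_SF$ is bounded, the contribution is $O(1)$.

If $S$ is a tree, then $n^{v(S)}p^{|S|}$ is of order $n$. The variable $D_SA$ is a function of the blocks of $\HH_n$ that meet $S$, and is bounded by a constant times their total size. So $ED_SA$ converges, by Lemma \ref{frozen}. By \eqref{coef}, $ED_SF$ converges to the same limit $\alpha_S$.

Suppose that $S$ has $\ell\ge2$ components. Since $A$ is a sum over blocks, $D_SA=0$ unless $S$ lies in a single block of $\HH_n\cup S$. Outside an event whose probability is smaller than any power of $n$, all blocks of $\HH_n$ have size at most $\log^2n$. By symmetry we may place the variables of $S$ at random in $V$, one after another. For $S$ to lie in one block of $\HH_n\cup S$, at least $\ell-1$ of them must fall in a block of $\HH_n$ that has already been hit. Therefore
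\[
|ED_SA|\le C\log^2n\,\Big(\frac{\log^2n}n\Big)^{\ell-1}.
\]
As $n^{v(S)}p^{|S|}\le Cn^\ell$, we get $n^{v(S)}p^{|S|}(ED_SA)^2=o(n)$. By \eqref{coef}, the contribution of this type is $o(n)$.

Finally, \eqref{lip} and \eqref{ES} give $\sum_{|S|>r}\|\PP_SF\|_2^2\le Cn/r$. There are finitely many types with $|S|\le r$, so \eqref{app} follows.

\emph{Step 4: normality.} By orthogonality, $\Var M_{n,r}/n\to\sum_{|T|\le r}\nu_T\alpha_T^2$. These sums are bounded in $r$, because $\Var F\le Cn$. Let $Y$ be any linear combination, with bounded coefficients, of the $\chi_S$ with $S$ a tree and $1\le|S|\le r$. The joint cumulant of $\chi_{S_1},\dots,\chi_{S_j}$ vanishes unless $S=\bigcup S_i$ is connected, and it is $O(p^{|S|})$. By \eqref{euler}, each cumulant of $Y$ is $O(n)$. Thus the cumulants of $Y/\sqrt n$ of order at least three tend to zero. The terms of $M_{n,r}$ with $|S|=1$ sum to $\alpha_1(|G_n|-cn)$, and they are orthogonal to the other terms. So $|G_n|-cn$ and $M_{n,r}$ are jointly asymptotically normal, and \eqref{joint} follows from \eqref{app} by letting $r\to\infty$.
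\end{proof}

\subsection*{MAX $k$-SAT}

We first assume that $w(c)>0$. The expected number of clauses of $\HH_n$ is at most $kc\delta n$. Hence, for a typical sequence, the number of clauses of $H_n^*$ that are not contained in the set of isolated ports of $H_n$ is at most $C_0\delta n$ with probability tending to one. The constant $C_0$ depends only on $k$ and $c$. We choose $\delta$ as in Lemma \ref{frozen} and such that $C_0\delta<w(c)/2$.

We shall need short clauses, and we imitate them with variables that are almost always false. A \emph{pin of order $M$} is a private variable $y$ that occurs in $M$ clauses $\bar y\vee R_1,\dots,\bar y\vee R_M$ and in exactly one other clause. Each $R_i$ is a disjunction of $k-1$ distinct ports, which occur in no other clause of the system.

\begin{lemma}\label{pin}
There are numbers $\eta_M\to0$ with the following property. If $(H_n)$ is typical and $y$ is a pin of order $M$ in a block of $H_n$ of bounded size, then
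\[
\limsup_nP(y\text{ is true in some optimal assignment of }H_n^*)\le\eta_M .
\]
\end{lemma}

\begin{proof}
Delete the $M$ clauses $\bar y\vee R_i$. The resulting sequence $H_n'$ is typical. Let $I$ be its set of isolated ports, and let $G=(H_n')^*$. By Lemma \ref{limit} and \eqref{poincare}, $W(G)/n\to w(c)$ in probability.

Form $G^+$ by adding $M$ independent uniform $k$-clauses on $I$, and choose an optimal assignment as a function of $G^+$. With probability tending to one, it violates at least $w(c)n/3$ of the clauses contained in $I$, and there are at most $2cn$ such clauses. Given $G^+$, the added clauses are a uniform sample from them. Also, $W(G^+)-W(G)$ is at least the number of added clauses that are violated. Therefore
\[
\limsup_nP\big(W(G^+)-W(G)\le1\big)\le\eta_M:=P\big(\mathrm{Bin}(M,w(c)/(6c))\le1\big).
\]
Deleting a literal from each added clause can only increase $W$. The added clauses use distinct ports with probability tending to one, and the law of $G$ is invariant under permutations and sign changes of $I$. So the same bound holds with $G+R_1+\dots+R_M$ in place of $G^+$.

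Suppose that $W(G+R_1+\dots+R_M)\ge W(G)+2$. Then every assignment with $y$ true violates at least $W(G)+2$ clauses of $H_n^*$. On the other hand, take an optimal assignment of $G$ and make $y$ false. It violates at most $W(G)+1$ clauses of $H_n^*$. So $y$ is false in every optimal assignment.
\end{proof}

A \emph{generalized forest} is defined like an admissible forest, except that its clauses may have any length between $1$ and $k$, and unit clauses may be repeated. The next lemma is the main step.

\begin{lemma}\label{switch}
Let $T$ be a generalized forest and let $u$ be a literal of one of its private variables. Let $T^+$ be $T$ with the unit clause $u$ added. Then $T\sim T^+$.
\end{lemma}

\begin{proof}
We may assume that $T$ is connected. Fix $N$, and put
\[
\Delta_N(H)=f(H\sqcup NT)-f(H\sqcup NT^+).
\]
We shall find a number $s_N$ such that, for every typical sequence,
\begin{equation}\label{five}
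\limsup_n|\Delta_N(H_n)-s_N|\le5 .
\end{equation}
This is enough. Indeed, $\Delta_{NN'}(H_n)$ is a sum of $N'$ values of $\Delta_N$ at typical sequences, so $|s_{NN'}-N's_N|\le5N'+5$. Exchanging $N$ and $N'$ shows that $s_N/N$ is a Cauchy sequence. Then \eqref{five} gives $T\sim T^+$.

\emph{The switch.} For $0\le j\le N$, build a tree $K_j$ as follows. Take $N$ copies of $T$, with copies $u_1,\dots,u_N$ of $u$, and a new private variable $z$. Add the clauses $u_i\vee z$, then $j$ unit clauses $z$ and $N-j$ unit clauses $\bar z$. In $K_N$ it is optimal to make $z$ true. In $K_0$ it is optimal to make $z$ false, because this satisfies $N$ unit clauses and violates at most $N$ others. Hence, for every $H$,
\begin{equation}\label{ends}
\Delta_N(H)=f(H\sqcup K_N)-f(H\sqcup K_0).
\end{equation}

Extend every short clause of $K_j$ to length $k$ with new pins of order $M$, which appear unnegated in that clause. This produces admissible trees $B_0,\dots,B_N$, so $\kappa_{B_j}>0$. They have different types, since they contain different numbers of negated literals. The number of new ports does not depend on $j$. For a typical $H_n$, let $H_n'$ be obtained by removing that many isolated ports. Then $H_n'\sqcup B_j$ and $H_n\sqcup K_j$ have the same background. Their optima agree if an optimal assignment of the former makes all the new pins false. They always differ by at most the number of clauses of $K_j$. By Lemma \ref{pin}, we can fix $M$ so large that $Nk\eta_M<1$ and, for all typical sequences and all $j$,
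\begin{equation}\label{pad}
\limsup_n|f(H_n'\sqcup B_j)-f(H_n\sqcup K_j)|\le\tfrac12 .
\end{equation}

\emph{Two moves.} Let $H$ contain blocks of all the types $B_j$, and let $\xi$ be a uniformly chosen optimal assignment of $H^*$. Put $b_j(H)=E(2\xi_z-1)$, where $z$ belongs to a block of type $B_j$. By symmetry the choice of the block does not matter. Put
\[
L(H)=\sum_{j=0}^Nb_j(H).
\]
We can turn a block $B_j$ into $B_{j\pm1}$ by changing the sign of $z$ in one of the extended unit clauses. The number of clauses satisfied by $\xi$ then changes by $\pm(2\xi_z-1)$ if the $k-1$ pins of this clause are false, and by zero otherwise. Along a typical sequence, the expected change is thus at least $\pm b_j-(k-1)\eta_M-o(1)$.

An \emph{up move} turns one block of type $B_j$ into $B_{j+1}$ for each $j<N$. Its net effect is to replace one $B_0$ by one $B_N$. A \emph{down move} turns one block of type $B_j$ into $B_{j-1}$ for each $j>0$, and has the opposite net effect. The moves do not alter the background, so we can bound the new optimum by evaluating at $\xi$. Recall that $|b_j|\le1$. For a typical sequence and large $n$, we obtain the following for moves made on disjoint sets of blocks:
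\begin{equation}\label{moves}
\begin{aligned}
&\text{$i$ up moves change $f(H_n)$ by at least } i\,(L(H_n)-2),\\
&\text{$i$ down moves change $f(H_n)$ by at least } i\,(-L(H_n)-2).
\end{aligned}
\end{equation}

\emph{Many moves.} Let $0<\varepsilon<\min_j\kappa_{B_j}$ and $\rho=1_{B_N}-1_{B_0}$. Take two typical sequences $H_n$ and $\hat H_n$. Make $\lfloor\varepsilon n\rfloor$ up moves in the first and $\lfloor\varepsilon n\rfloor$ down moves in the second. By Lemma \ref{limit} and \eqref{moves},
\begin{align*}
\Lambda(\kappa+\varepsilon\rho)-\Lambda(\kappa)&\ge\varepsilon\big(\limsup L(H_n)-2\big),\\
\Lambda(\kappa-\varepsilon\rho)-\Lambda(\kappa)&\ge\varepsilon\big(-\liminf L(\hat H_n)-2\big).
\end{align*}
Since $\Lambda$ is concave, the sum of the left sides is at most zero. So $\limsup L(H_n)\le\liminf L(\hat H_n)+4$. Consequently there is a number $s_N$ such that all limit points of $L$, along all typical sequences, lie in $[s_N-2,s_N+2]$.

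\emph{One move.} Apply \eqref{moves} with $i=1$ to the typical sequences $H_n'\sqcup B_0$ and $H_n'\sqcup B_N$. For large $n$ this gives
\[
L(H_n'\sqcup B_0)-2\le f(H_n'\sqcup B_N)-f(H_n'\sqcup B_0)\le L(H_n'\sqcup B_N)+2 .
\]
The limit points of the middle term lie within $4$ of $s_N$. Together with \eqref{ends} and \eqref{pad}, this proves \eqref{five}.
\end{proof}

If $\omega$ is an assignment of the private variables of $T$, let $T|_\omega$ be the system on the ports of $T$ obtained by substituting $\omega$. The following lemma will be used at all temperatures.

\begin{lemma}\label{split}
In model (a), suppose that $T\sim T|_\omega$ for every admissible forest $T$ and every $\omega$. Then $T\sim T^\circ$ for every admissible forest $T$.
\end{lemma}

\begin{proof}
Give each clause of $T$ its own copies of the private variables that it contains. The result $T'$ is an admissible forest. Choose any $\omega$, and let $\omega'$ give each copy the value of its original. Then $T|_\omega=T'|_{\omega'}$. Every clause of $T'$ has a private variable of its own, so there is an $\omega''$ that satisfies all the clauses. Thus $T\sim T|_\omega=T'|_{\omega'}\sim T'\sim T'|_{\omega''}=T^\circ$.
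\end{proof}

The case $w(c)=0$ needs a separate argument, which also covers the largest density with this property.

\begin{lemma}\label{sat}
If $w(c)=0$, then $\Var W(G_n)=o(n)$.
\end{lemma}

\begin{proof}
Let $G$ be a random formula on $n$ variables with clause probability $p'$, where $p'\le p$ and $p'/p\to1$. Fix $M$, and let $X$ be the increase of $W(G)$ caused by a uniform set of $M$ clauses of length $k-1$. We first show that $P(X\ge2)\to0$.

Extend $G$ to a random formula $\hat G$ with $k$ more variables $y_1,\dots,y_k$ and the same clause probability. Then $EW(\hat G)=o(n)$. Consider the event that $y_1\vee\dots\vee y_k$ is present, and that each $y_i$ lies in exactly $M$ other clauses, always negated and with no other $y_j$. Its probability is at least $c_Mp'$ for some $c_M>0$. On this event the $y_i$ carry $k$ independent uniform sets of clauses of length $k-1$. If each set alone raises $W(G)$ by at least $2$, then every optimal assignment of $\hat G$ makes all the $y_i$ false, and so violates $y_1\vee\dots\vee y_k$. We sum over all the clauses with $k$ positive literals, using symmetry and Jensen's inequality:
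\[
EW(\hat G)\ge\binom{n+k}kc_Mp'\,E\big[P(X\ge2\mid G)^k\big]\ge c_M'\,n\,P(X\ge2)^k .
\]
So $P(X\ge2)\to0$. The same follows for $M$ random clauses of length $k$, since deleting literals only increases $W$.

Now fix $N$, and write $G_n$ as the union of $\lceil n/N\rceil$ independent, identically distributed random formulas with independent clauses. The number of clauses in one of them has bounded moments. By the above, adding it to the union of the others raises $W$ by at most one, with probability tending to one. The Efron--Stein inequality \eqref{efron} gives $\limsup\Var W(G_n)/n\le1/N$. Let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, and of Theorem \ref{approx} for MAX $k$-SAT]
If $w(c)=0$, then Lemma \ref{sat} shows that $ED_SF\to0$ for every tree $S$. So Theorem \ref{approx} holds with all $\alpha_S=0$, and $\sigma=0$.

Let $w(c)>0$, and let $T$ be an admissible forest. To each private variable $v$, attach unit clauses that ask for the value $\omega_v$, as many as the degree of $v$. It is then optimal to follow $\omega$, so the new system has the same effect on $f$ as $T|_\omega$. Repeated use of Lemma \ref{switch} gives $T\sim T|_\omega$. Lemma \ref{split} and Proposition \ref{criterion} now prove Theorem \ref{approx}.

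Removing a clause that is violated by an optimal assignment lowers $W$ by one. Hence $\sum_ep\,ED_eW\ge EW(G_n)$, which gives
\begin{equation}\label{alpha}
-c\,\alpha_1\ge w(c).
\end{equation}
So $\sigma^2\ge c\alpha_1^2>0$. Finally, a given assignment violates a fraction $2^{-k}$ of all the clauses, so $\alpha_1\ge-2^{-k}$ for every $c$. By \eqref{joint}, the limiting variance for $|G_n|-W(G_n)$ is $c(1+\alpha_1)^2+\tilde\sigma^2>0$.
\end{proof}

\section{Models at positive temperature}

At positive temperature the switch is replaced by a derivative and a moment problem. We say that a quantity defined in terms of $H_n$ has a \emph{universal limit} if it converges, to the same limit, along all typical sequences. If $f(H_n\sqcup T)-f(H_n\sqcup T')$ has a universal limit, then $T\sim T'$, by telescoping.

\begin{lemma}\label{deriv}
Let $T$ be an admissible forest, and let $h$ be a function of the private spins of one of its blocks. Let $T(s)$ be $T$ with the extra factor $e^{sh}$. Then $\frac{d}{ds}f(H_n\sqcup T(s))|_{s=0}$ has a universal limit.
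\end{lemma}

\begin{proof}
By moving the other blocks into $H_n$, we may assume that $T$ is a tree. Let $K_n=H_n\sqcup T$, and let $K_n^s$ be obtained by replacing every block of type $T$ with $T(s)$. The functions $g_n(s)=f(K_n^s)$ are convex. By Lemma \ref{limit}, $g_n/n$ converges to a convex function $g$ which does not depend on the sequence. By symmetry, $g_n'(0)$ equals $m_T(K_n)$ times the derivative in the statement, and $m_T(K_n)/n\to\kappa_T>0$. So it suffices to show that $g$ is differentiable at $0$.

Pair each block of type $T$ in one copy of $K_n$ with the corresponding block in a second copy. Let $h_i$ and $h_i'$ be the two copies of $h$ in the $i$th pair. For any signs $\epsilon_i$, the factor $\exp(s\sum\epsilon_i(h_i-h'_i))$ turns $K_n\sqcup K_n$ into a system isomorphic to $K_n^s\sqcup K_n^{-s}$. Average over independent uniform signs. Lemma \ref{super} and Jensen's inequality give
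\begin{align*}
g_n(s)+g_n(-s)\le f(K_n^s\sqcup K_n^{-s})
&\le f(K_n\sqcup K_n)+E\log\Big\langle\prod_i\cosh\big(s(h_i-h_i')\big)\Big\rangle\\
&\le f(K_n\sqcup K_n)+Cs^2n .
\end{align*}
Since $f(K_n\sqcup K_n)/n\to2\Lambda(\kappa)=2g(0)$, we get $g(s)+g(-s)-2g(0)\le Cs^2$. A convex function with this property is differentiable at $0$.
\end{proof}

\begin{lemma}\label{moments}
Let $Y_n$ be uniformly bounded random variables whose laws are defined in terms of $H_n$. Let $z_j\to0$ be distinct real numbers. If $E[Y_n/(1+z_jY_n)]$ has a universal limit for every large $j$, then the law of $Y_n$ has a universal weak limit.
\end{lemma}

\begin{proof}
Let $Y$ and $Y'$ be two subsequential limits, possibly along different typical sequences. The functions $E[Y/(1+zY)]$ and $E[Y'/(1+zY')]$ are analytic near zero and agree at the points $z_j$. So $Y$ and $Y'$ have the same moments. Being bounded, they have the same law.
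\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}, and of Theorem \ref{approx} at positive temperature]
Let $T$ be an admissible forest. We show that $T\sim T^\circ$ in each model.

\emph{Model (b).} Let $v$ be a private vertex of $T$. Let $Y_n$ be the Gibbs probability, in $(H_n\sqcup(T-v))^*$, that all the neighbors of $v$ have spin $0$. Then
\[
f(H_n\sqcup T)-f(H_n\sqcup(T-v))=E\log(1+\lambda Y_n).
\]
Attach $j$ new private leaves to $v$. Up to a constant factor, this changes the fugacity of $v$ to $z_j=\lambda(1+\lambda)^{-j}$. Lemma \ref{deriv}, applied to the enlarged forest with $h=\xi_v$, shows that $E[z_jY_n/(1+z_jY_n)]$ has a universal limit. By Lemma \ref{moments}, so does $E\log(1+\lambda Y_n)$. Hence $T\sim T-v$. Removing the private vertices one by one gives $T\sim T^\circ$.

\emph{Models (c) and (d).} Put $\zeta(a,b)=q1\{a=b\}-1$, with $q=2$ in (d). The factor of an edge is proportional to $1+\vartheta\zeta$, where $0<|\vartheta|<1$. Let $e=uv$ be an edge of $T$, with parameter $\vartheta$. Let $Y_n=\langle\zeta(\xi_u,\xi_v)\rangle$ in $(H_n\sqcup(T-e))^*$. Up to an additive constant,
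\[
f(H_n\sqcup T)-f(H_n\sqcup(T-e))=E\log(1+\vartheta Y_n).
\]
Replace $e$ by a path of $j\ge3$ edges with the same label as $e$ and with new private interior vertices. We have
\[
\sum_b\big(1+\vartheta\zeta(a,b)\big)\big(1+\vartheta'\zeta(b,a')\big)=q\big(1+\vartheta\vartheta'\zeta(a,a')\big),
\]
so the path acts as an edge with parameter $\vartheta^j$. Apply Lemma \ref{deriv} with $h$ equal to $\zeta$ on the second edge of the path. The factor of this edge becomes proportional to $1+\vartheta(s)\zeta$, with $\vartheta(0)=\vartheta$ and with nonzero derivative at $s=0$. Hence $E[Y_n/(1+\vartheta^jY_n)]$ has a universal limit. Lemma \ref{moments} gives $T\sim T-e$. After all the edges have been removed, each private vertex contributes $\log q$. So $T\sim T^\circ$.

\emph{Model (a).} Let $T[t]$ be $T$ with the factor $\exp(\sum t_v\xi_v)$, where the sum is over the private variables. Attach to such a variable $v$ a clause containing $k-1$ new private variables. Up to a constant factor, this changes $t_v$ by $\pm b$, according to the sign of $v$ in the clause, where
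\[
b=\log\frac{2^{k-1}}{2^{k-1}-1+e^{-\beta}}>0 .
\]
So if all the $t_v$ lie in $b\mathbb Z$, then $T[t]$ acts as an admissible forest, and $\partial f(H_n\sqcup T[t])/\partial t_v$ has a universal limit by Lemma \ref{deriv}. Fix all the coordinates of $t$ except $t_v$. Up to a term which does not depend on $t_v$,
\[
f(H_n\sqcup T[t])=E\log(1+e^{t_v}Y_n),
\]
where $Y_n$ is the ratio of the partition functions with $\xi_v=1$ and with $\xi_v=0$, at $t_v=0$. Since $v$ is private, $Y_n\le e^{\beta\|T\|}$. Lemma \ref{moments}, with $z_j=e^{-jb}$, shows that the law of $Y_n$ has a universal limit. Changing one coordinate at a time, we obtain $T\sim T[t]$ for every $t$ with coordinates in $b\mathbb Z$.

Take $t_v=jb(2\omega_v-1)$ and let $j\to\infty$. Then
\[
f(H\sqcup T[t])-\sum_vt_v\omega_v-f(H\sqcup T|_\omega)\to0
\]
uniformly in $H$, because changing the private spins affects only the clauses of $T$. Hence $T\sim T|_\omega$, and Lemma \ref{split} gives $T\sim T^\circ$.

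Proposition \ref{criterion} now proves Theorem \ref{approx}. It remains to check that $\sigma>0$. We always have $D_eF\le0$. With probability bounded away from zero, no other constraint meets $e$, and then $D_eF$ is a negative constant. So $\alpha_1<0$, and $\sigma^2\ge c\alpha_1^2>0$.
\end{proof}

\section{A fixed number of constraints}

\begin{proof}[Proof of Corollary \ref{fixed}]
Let $g$ be bounded and Lipschitz, and put
\[
a_n(j)=Eg\Big(\frac{F(G_{n,j})-EF(G_n)}{\sqrt n}\Big).
\]
The instances $G_{n,j}$ can be coupled so that they increase with $j$. By \eqref{lip}, $|a_n(j)-a_n(m)|\le C|j-m|/\sqrt n$. Given $|G_n|=j$, the instance $G_n$ has the law of $G_{n,j}$. Condition on the event that $|G_n|$ is within $\varepsilon\sqrt n$ of $cn$. By \eqref{joint},
\[
\limsup_n\big|a_n(m)-E\big[g(\alpha_1Z_1+Z_2)\,\big|\,|Z_1|\le\varepsilon\big]\big|\le C\varepsilon .
\]
Letting $\varepsilon\to0$ gives $(F(G_{n,m})-EF(G_n))/\sqrt n\Rightarrow Z_2$. By Azuma's inequality, $(F(G_{n,m})-EF(G_{n,m}))/\sqrt n$ has uniformly sub-Gaussian tails. So the difference of the two centerings is $O(\sqrt n)$, and the first two moments converge. This proves the limit theorem.

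Now consider MAX $k$-SAT. If $w(c)=0$, then $\tilde\sigma=0$ by Lemma \ref{sat}. Let $w(c)>0$. Let $I_e$ be the indicator that no clause of $G_n$ other than $e$ meets $e$, and put $Y=\sum_e(x_e-p)I_e$. Adding one clause changes $Y$ by a bounded amount, so $\Var Y\le Cn$ by \eqref{ES}. When $I_e=1$ we have $D_eF=0$. Therefore
\[
\Cov(F-\alpha_1|G_n|,\ Y)=p(1-p)\sum_eE\big[I_e(D_eF-\alpha_1)\big]=-\alpha_1p(1-p)\sum_eEI_e .
\]
The probabilities $EI_e$ are bounded away from zero, and $\alpha_1<0$ by \eqref{alpha}. So this covariance is of order $n$. By the Cauchy--Schwarz inequality, $\tilde\sigma^2=\lim\Var(F-\alpha_1|G_n|)/n>0$.
\end{proof}

\section{Appendix}

We use the Efron--Stein inequality in the following form (Boucheron et al.\ (2013), Chapter 3). If $g$ is a square integrable function of independent variables $X_1,\dots,X_j$, and $g_i$ does not depend on $X_i$, then
\begin{equation}\label{efron}
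\Var g\le\sum_iE(g-g_i)^2 .
\end{equation}

Let $\Pi$ be a Poisson process with finite intensity $\mu$, and let $g$ be a functional whose increments $g(\Pi+e)-g(\Pi)$ are bounded. Then (Last and Penrose (2017), Chapters 18 and 19)
\begin{equation}\label{poincare}
\Var g(\Pi)\le\int E\big(g(\Pi+e)-g(\Pi)\big)^2\mu(de).
\end{equation}
If $\Pi_t$ has intensity $(1-t)\mu_0+t\mu_1$, then
\begin{equation}\label{poisson}
\frac d{dt}Eg(\Pi_t)=\int E\big(g(\Pi_t+e)-g(\Pi_t)\big)\,(\mu_1-\mu_0)(de).
\end{equation}

The last statement is the usual description of a subcritical random hypergraph.

\begin{lemma}\label{frozen}
If $\delta$ is small enough, depending only on $k$ and $c$, then the following hold.
\begin{itemize}
\item[(i)] The block $K$ of any given variable in $\HH_n$ satisfies $P(\|K\|>t)\le Ce^{-t/C}$.
\item[(ii)] The blocks of finitely many given variables, each specified as a port or as private, are distinct admissible trees with probability tending to one. Their joint law, as rooted blocks, converges.
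\item[(iii)] We have $E\|m(\HH_n)/n-\kappa\|\to0$, where $\|\kappa\|<\infty$ and $\kappa_T>0$ exactly when $T$ is an admissible tree.
\end{itemize}
\end{lemma}

\begin{proof}
The exploration of a block is dominated by a branching process with two types, whose offspring laws have uniformly bounded exponential moments. A private variable has on average $O(\delta)$ private children and $O(1)$ ports as children. A port has on average $O(\delta)$ children. The mean matrix thus has spectral radius $O(\sqrt\delta)$, and the process is subcritical for small $\delta$. This gives (i).

An exploration of bounded size closes a cycle, or meets another such exploration, with probability $O(1/n)$. The binomial offspring laws converge to Poisson laws. This gives (ii). Applying (ii) to one and to two variables shows that $m_T(\HH_n)/n$ converges in $L^2$ to a constant $\kappa_T$. Every admissible tree has positive probability in the limiting branching process, and no other block does. By (i), the blocks of size greater than $t$ contribute at most $Ce^{-t/C}$ to $E\|m(\HH_n)\|/n$. This gives (iii).
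\end{proof}

\section*{References}
{\small
\begin{description}\setlength{\itemsep}{0pt}
\item Achlioptas, D., Naor, A. and Peres, Y. (2007). On the maximum satisfiability of random formulas. \emph{J. ACM} 54.
\item Bayati, M., Gamarnik, D. and Tetali, P. (2013). Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. \emph{Ann. Probab.} 41, 4080--4115.
\item Boucheron, S., Lugosi, G. and Massart, P. (2013). \emph{Concentration Inequalities}. Oxford University Press.
\item Broder, A., Frieze, A. and Upfal, E. (1993). On the satisfiability and maximum satisfiability of random 3-CNF formulas. \emph{Proc. SODA}, 322--330.
\item Cao, S. (2021). Central limit theorems for combinatorial optimization problems on sparse Erd\H os--R\'enyi graphs. \emph{Ann. Appl. Probab.} 31, 1687--1723.
\item Chatterjee, A., Coja-Oghlan, A., M\"uller, N., Riddlesden, C., Rolvien, M., Zakharov, P. and Zhu, H. (2024). The number of random 2-SAT solutions is asymptotically log-normal. \emph{Proc. APPROX/RANDOM}.
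\item Chatterjee, S. (2014). A short survey of Stein's method. arXiv:1404.1392.
\item Chen, W.-K., Dey, P. and Panchenko, D. (2017). Fluctuations of the free energy in the mixed $p$-spin models with external field. \emph{Probab. Theory Related Fields} 168, 41--53.
\item Coja-Oghlan, A., Efthymiou, C., Jaafari, N., Kang, M. and Kapetanopoulos, T. (2018). Charting the replica symmetric phase. \emph{Comm. Math. Phys.} 359, 603--698.
\item Coppersmith, D., Gamarnik, D., Hajiaghayi, M. and Sorkin, G. (2004). Random MAX SAT, random MAX CUT, and their phase transitions. \emph{Random Structures Algorithms} 24, 502--545.
\item Franz, S. and Leone, M. (2003). Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} 111, 535--564.
\item Glasgow, M., Kwan, M., Sah, A. and Sawhney, M. (2025). A central limit theorem for the matching number of a sparse random graph. \emph{J. London Math. Soc.} 111.
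\item Guerra, F. and Toninelli, F. L. (2004). The high temperature region of the Viana--Bray diluted spin glass model. \emph{J. Stat. Phys.} 115, 531--555.
\item Janson, S. (1994). Orthogonal decompositions and functional limit theorems for random graph statistics. \emph{Mem. Amer. Math. Soc.} 111, no.\ 534.
\item Last, G. and Penrose, M. (2017). \emph{Lectures on the Poisson Process}. Cambridge University Press.
\item Mordant, G. (2026). A central limit theorem for the random assignment problem. arXiv:2608.05123.
\item Panchenko, D. (2008). On differentiability of the Parisi formula. \emph{Electron. Commun. Probab.} 13, 241--247.
\item Panchenko, D. and Talagrand, M. (2004). Bounds for diluted mean-fields spin glass models. \emph{Probab. Theory Related Fields} 130, 319--336.
\item Salez, J. (2016). The interpolation method for random graphs with prescribed degrees. \emph{Combin. Probab. Comput.} 25, 436--447.
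\item Su, Z.-Y. (2026). A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization. arXiv:2611.31241.
\item Zhang, N., Reding, L. and Peligrad, M. (2020). On the quenched central limit theorem for stationary random fields under projective criteria. \emph{J. Theoret. Probab.} 33, 2351--2379.
\end{description}}

\end{document}
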